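\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step (#1)}:}

\begin{document}
\title{Rank two representations of the $S$-fundamental group scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
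\begin{abstract}
Let $X$ be a smooth projective variety in characteristic $p>2$ which lifts to $W_2(k)$ or, more generally, on which Bogomolov's lemma holds and global $1$-forms on \'etale covers are closed. We show that every surjection from the $S$-fundamental group scheme of $X$ onto $\SL_2$ comes, up to Frobenius, from a curve or from a Drinfeld shtuka. This is an analogue in characteristic $p$ of the theorem of Corlette and Simpson.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$. A vector bundle on $X$ is numerically flat if it is nef and has nef dual. Over $\mathbb C$, such bundles are built by extensions from unitary representations of the topological fundamental group. In any characteristic they form a Tannakian category, whose group is the $S$-fundamental group scheme $\pi_1^S(X)$ (\cite{bps}, \cite{langer1}). The \emph{monodromy} of a numerically flat bundle is the image of the corresponding representation.

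In characteristic $p$, the group $\pi_1^S$ is known to have many formal properties of a fundamental group. Langer proved Lefschetz and K\"unneth theorems (\cite{langer1}, \cite{langer2}), and Hogadi and Mehta proved birational invariance \cite{hm}. This leaves the question of what its representations actually are. Over $\mathbb C$, the first nonabelian case is answered by Corlette and Simpson \cite{cs}: a Zariski dense representation of the fundamental group in $\SL_2(\mathbb C)$ either factors projectively through an orbicurve, or is pulled back from a polydisk Shimura stack. Their proof rests on harmonic maps and Hodge theory. We prove a corresponding statement in characteristic $p$, in which shtukas replace Shimura varieties.

From now on $k$ has characteristic $p>2$, and $F$ denotes the absolute Frobenius. A \emph{fibration} is a morphism $f:X\to C$ to a smooth projective curve with $f_*\sO_X=\sO_C$. We write $\ad E$ for the bundle of traceless endomorphisms of $E$.

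\begin{defn}
A \emph{shtuka} on $X$ (of rank two, with constant legs; cf.\ \cite{drinfeld}) consists of a smooth projective geometrically connected curve $T_0$ over a finite field $\F_q\subset k$, $q=p^e$, a rank two bundle $\sE$ on $X\times_{\F_q}T_0=X\times_kT$, where $T=T_0\otimes k$, and an isomorphism
$$(F^e\times {\rm id}_{T_0})^*\sE\cong \sE \qquad\text{over } X\times(T\setminus S)$$
for a finite set $S\subset T(k)$.

A rank two bundle $E$ on $X$ \emph{comes from a shtuka} if $F^{a*}E\cong \sE_t$ for some shtuka, some $t\notin S$ and some $a\geq 0$. It \emph{comes from a curve} if, for some $a\geq0$, the bundle $\ad(F^{a*}E)$ is trivial on the generic fiber of a fibration.
\end{defn}

Let $d=\dim X\geq 2$ and fix a very ample divisor $H$. We assume two properties of $1$-forms which always hold in characteristic zero.
\begin{enumerate}
\item[(B)] If a line bundle $M$ with $MH^{d-1}>0$ has a nonzero map to $\Omega^1_X$, then $M^2H^{d-2}\leq 0$.
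\item[(C)] Every global $1$-form on a finite \'etale cover of $X$ is closed.
\end{enumerate}
Both hold if $X$ lifts to $W_2(k)$. In that case (C) is due to Deligne and Illusie \cite{di}. Condition (B) follows from Langer's theorem \cite{langer-higgs} that semistable Higgs sheaves of rank at most $p$ satisfy Bogomolov's inequality, applied to $M\oplus\sO_X$.

\begin{thm}\label{main}
Suppose $X$ satisfies {\rm (B)} and {\rm (C)}. Then every numerically flat bundle of rank two on $X$ with monodromy $\SL_2$ comes from a curve or from a shtuka.
\end{thm}

By \cite{hm}, this describes the $\SL_2$-quotients of $\pi_1^S$ as soon as one smooth projective birational model satisfies (B) and (C). The proof also gives a theorem on the \'etale fundamental group. Write $E_\rho$ for the bundle attached to a representation $\rho$.

\begin{cor}\label{etale}
Suppose $X$ satisfies {\rm (B)} and {\rm (C)}. There are finitely many fibrations of $X$ and finitely many shtukas on $X$ with the following property. Apart from finitely many conjugacy classes, every continuous $\rho:\pi_1^{\text{\rm \'et}}(X)\to \SL_2(\overline{\F}_p)$ with nonsolvable image is projectively trivial on the geometric generic fiber of one of the fibrations, or has $E_\rho$ a fiber of one of the shtukas. Only $O(p^m)$ conjugacy classes with nonsolvable image in $\SL_2(\F_{p^m})$ are not of the first kind.
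\end{cor}

The example in Section \ref{example} shows that shtukas cannot be omitted from either statement. We do not know what happens without (B) and (C), or for $p=2$.

Here is the plan of the proof. The Frobenius pull backs of $E$ sweep out a subvariety $N$ of the moduli space of stable bundles. Frobenius pull back acts on $N$ as the composite of the relative Frobenius of $N$ with the Verschiebung $V$. If $V$ is not birational, the bundles in $N$ carry several flat connections, and the differences of these produce a fibration. If $V$ is birational and $N$ is a curve, the universal bundle is a shtuka. The main work is the case where $V$ is birational and $\dim N\geq2$. There we attach to $N$ a polynomial on the N\'eron--Severi space of $X$, and show that it is annihilated by the wave operator of the intersection form. Playing the Hodge index theorems on $X$ and on $N$ against each other then yields a nef class of square zero (Theorem \ref{vanishing}), and this class defines a fibration.

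The idea of applying Hrushovski's theorem to the Verschiebung is due to Esnault and Mehta \cite{em}. Laszlo \cite{laszlo} found a nonconstant family of bundles on a curve fixed by a power of the Verschiebung. Analogues of the Corlette--Simpson theorem with $\ell$-adic and crystalline coefficients are studied by Krishnamoorthy and P\'al \cite{kp}. We know of no earlier classification with coefficients of characteristic $p$.

\section{Frobenius cycles}

In Sections 2--4 we assume (B) and (C). For $\alpha,\beta\in N^1(X)_{\mathbb R}$ put $\alpha\cdot\beta=\alpha\beta H^{d-2}$ and $\alpha^2=\alpha\cdot\alpha$. By the Hodge index theorem, two classes in the cone $\{\alpha^2\geq0,\ \alpha\cdot H\geq 0\}$ have nonnegative product, and the product vanishes only if they are proportional. Degree and (semi)stability refer to slopes with respect to $H$. A reflexive sheaf is a numerically flat bundle if and only if it is strongly semistable with ${\rm ch}_1H^{d-1}={\rm ch}_2H^{d-2}=0$, and its Chern classes are then numerically trivial (\cite{langer1}, 4.1; \cite{langer2}, 2.2).

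A saturated rank one subsheaf $L$ of a rank two reflexive sheaf $E$ with trivial determinant gives
\begin{equation}\label{ext}
0\to L\to E\to L^{-1}\otimes I_Z\to 0,\qquad c_2(E)H^{d-2}=\deg Z-L^2,
\end{equation}
where $\deg Z$ is the degree of the codimension two part of $Z$. Call $E$ \emph{balanced} if it is locally free and $c_2(E)H^{d-2}=0$. In that case $Z$ is empty or of pure codimension two. Hence $L^2\geq 0$, with equality exactly when $L$ is a subbundle. If also $L\cdot H=0$, then $L$ is a numerically trivial subbundle.

Let $\mathfrak M$ be the reduced moduli space of stable rank two bundles with trivial determinant and numerically trivial $c_2$. It is locally closed in the projective moduli scheme $\overline{\mathfrak M}$ of Gieseker semistable sheaves with the Hilbert polynomial of $\sO_X^2$, and universal bundles exist \'etale locally on the stable locus (\cite{maruyama}, \cite{langer-ss}). Call $E\in\mathfrak M$ \emph{strongly irreducible} if every $F^{a*}E$ is stable on every connected finite \'etale cover of $X$.

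\begin{lem}\label{irred}
A rank two bundle $E$ is strongly irreducible if and only if it is numerically flat with monodromy $\SL_2$. In that case $\ad E$ has no torsion free rank one quotient of degree $\leq 0$.
\end{lem}
\begin{proof}
Suppose $E$ has monodromy $\SL_2$, and $F^{a*}E$ is not stable on a Galois \'etale cover with group $G$. There it has a numerically trivial line subbundle. The product of its conjugates descends to a numerically trivial line subbundle of ${\rm Sym}^{|G|}F^{a*}E$. Then $\SL_2(k)$ preserves a nonempty finite subset of $\mathbb P^1(k)$, which is absurd.

Conversely, a strongly irreducible $E$ is numerically flat. If its monodromy were smaller than $\SL_2$, then $F^{a*}E$ would have reduced monodromy of dimension at most two for large $a$. The identity component would fix a line, giving a degree zero subbundle on the \'etale cover defined by the group of components.

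Since $\ad E$ is self dual, a quotient as in the last assertion gives a nonzero traceless map $L\otimes E\to E$ with $L\cdot H\geq0$. By stability $L\cdot H=0$ and the determinant is nonzero, so $L^{\otimes2}$ is trivial. On an \'etale cover trivializing $L$ we get a nonscalar endomorphism of a stable bundle, a contradiction.
\end{proof}

Pulling back families on $X\times T$ by the absolute Frobenius of $X\times T$ defines a $k$-morphism $\phi:E\mapsto F^*E$ on the open subset of $\mathfrak M$ where $F^*E$ is stable. It factors as the relative Frobenius of $\mathfrak M$ followed by the Verschiebung $V:G\mapsto F_{X/k}^*G$, where $G$ is a bundle on the twist $X^{(p)}$.

\begin{defn}
A \emph{Frobenius cycle} is a sequence $N=N_0,N_1,\dots,N_e=N$ of irreducible closed subvarieties of $\mathfrak M$ of dimension $n\geq1$ such that $\phi$ induces dominant rational maps $N_i\dashrightarrow N_{i+1}$. We write $V_i:N_i^{(p)}\dashrightarrow N_{i+1}$ for the Verschiebung, and put $q=p^e$ and $\psi=\phi^e|_N$. Thus
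$$\deg\psi=q^n\prod_i\deg V_i.$$
\end{defn}

\begin{lem}\label{periodic}
In a Frobenius cycle, the $\psi$-periodic points are dense in $N$. The corresponding bundles are trivial on finite \'etale covers.
\end{lem}
\begin{proof}
The second assertion is the theorem of Lange and Stuhler \cite{ls}. Let $U$ be a dense open subset of the smooth locus of $N$ which $\psi$ maps into the smooth locus. Spread everything out over a regular finitely generated $\F_p$-algebra $R\subset k$, keeping smoothness, irreducibility of geometric fibers, dominance of $\psi$ on them, and $d\psi=0$. Let $\hat R$ be the completed strict henselization of $R$ at a closed point, with maximal ideal $\mathfrak m$.

By Hrushovski's theorem (\cite{varshavsky}, 0.1), the special fiber of $U$ has a point $x$ with $\psi(x)={\rm Frob}^j(x)$ for some $j$, where ${\rm Frob}$ is the Frobenius of a finite field of definition. The orbit of $x$ consists of Galois conjugates of $x$. So it stays in $U$ and has a finite period $m$. The lifts of $x$ to $U(\hat R)$ form a nonempty complete metric space. Since $d\psi=0$, the map $\psi^m$ turns congruences modulo $\mathfrak m^i$ into congruences modulo $\mathfrak m^{2i}$, and so it has a fixed point there. Hence the fixed scheme of $\psi^m$ in $U$ has nonempty generic fiber over $R$, and therefore a $k$-point.
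\end{proof}

\begin{lem}\label{descent}
{\rm (1)} Let $X'\to X$ be a connected Galois \'etale cover with group $G$, and $f':X'\to C'$ a $G$-equivariant fibration. Let $W$ be a bundle on $X$ with $W|_{X'}=f'^*W'$. If the kernel of the action of $G$ on $C'$ acts trivially on $W'$, then $W$ is trivial on the generic fiber of the fibration $X\to C'/G$.

{\rm (2)} Fix a fibration of $X$. In a family of bundles on $X$ over a variety, suppose that the generic member, or a dense set of members, is trivial on the generic fiber. Then so is every numerically flat member.
\end{lem}
\begin{proof}
(1) is Galois descent for $W'$ at the generic point of $C'$. For (2), semicontinuity shows that every member has at least as many independent sections on the generic fiber as its rank. The geometric generic fiber is integral, because the base is a curve. On an integral projective variety, a nonzero section of a numerically flat bundle vanishes nowhere, as one sees by restricting to curves. So these sections are independent at every point.
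\end{proof}

\begin{prop}\label{higgs}
Suppose that, in a Frobenius cycle, $N$ contains a strongly irreducible bundle and $\deg V_{e-1}>1$. Then there is a fibration of $X$ such that $\ad E$ is trivial on its generic fiber for every numerically flat $E\in N$.
\end{prop}
\begin{proof}
Put $V=V_{e-1}$ and $A=k[\epsilon]/(\epsilon^3)$. If $V$ is separable, its general fiber has two distinct points. Otherwise $V$ generically factors through a purely inseparable map of degree $p\geq3$ from $N_{e-1}^{(p)}$, and its general closed fiber contains $\Spec A$. By Lemma \ref{irred} and openness, $\ad E_t$ has no rank one quotient of degree $\leq0$ for general $t\in N$. Let $t$ be a periodic point which is general in both senses. Let $X'\to X$ be a connected Galois \'etale cover, with group $G$, which trivializes $E_t$. The trivial connection on $X'$ descends to a connection $\nabla_0$ on $E_t$.

We first find a nonzero $\vartheta\in H^0(X,\ad E_t\otimes\Omega^1_X)$ with $\vartheta\wedge\vartheta=0$. Each point of $V^{-1}(t)$ exhibits $E_t$ as a Frobenius pull back, and so gives an integrable connection $\nabla_0+\vartheta$. Both connections induce $d$ on $\det E_t=\sO_X$, so $\vartheta$ is traceless. On $X'$, integrability reads $d\vartheta+\vartheta\wedge\vartheta=0$, and $d\vartheta=0$ by (C). By Cartier descent the connection determines the point. Thus one of two distinct points gives $\vartheta\neq0$. In the same way, a subscheme $\Spec A\subset V^{-1}(t)$ gives $\vartheta_0+\epsilon\vartheta_1+\epsilon^2\vartheta_2$ with vanishing exterior square and $\vartheta_1\neq 0$. We take $\vartheta=\vartheta_0$ if it is nonzero, and $\vartheta=\vartheta_1$ otherwise.

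The values of $\vartheta$ commute, and commuting elements of $\mathfrak{sl}_2$ are proportional. So the map $\ad E_t\to\Omega^1_X$ given by $\vartheta$ has rank one. Let $M_t$ be the double dual of its image. Then $M_t\cdot H>0$, and $M_t^2\leq0$ by (B). On $X'$, the constant sections of $\ad E_t$ generate $M_t$ outside codimension two. Two general members of this linear system have no common component, so they are disjoint and $M_t^2=0$. We obtain a $G$-equivariant morphism from $X'$ to the space of lines in $\mathfrak{sl}_2$, whose image is an irreducible curve. This curve spans $\mathfrak{sl}_2$, since a $G$-stable plane would give a rank one quotient of $\ad E_t$ of degree zero. Let $X'\to C'$ be the Stein factorization. An element of $G$ acting trivially on $C'$ acts on $\mathfrak{sl}_2$ by a scalar, which must be $1$. By Lemma \ref{descent}(1), $\ad E_t$ is trivial on the generic fiber of a fibration $f_t$, whose fiber class is proportional to $M_t$.

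The conditions $M_t^2=0$ and $0<M_t\cdot H\leq\mu_{\max}(\Omega^1_X)$ leave finitely many numerical classes. A fibration is determined by the ray of its fiber class. So by Lemma \ref{periodic} one fibration serves for a dense set of $t$, and Lemma \ref{descent}(2) finishes the proof.
\end{proof}

\section{A numerical vanishing theorem}

By a \emph{family} we now mean a rank two bundle $\sE$ on $X\times T$, with $T$ a smooth projective variety, whose fibers $\sE_t$ are balanced. Its determinant is pulled back from $T$. The family is \emph{semistable} if all its fibers are. It \emph{covers} a subvariety $N\subset\mathfrak M$ if it induces a dominant generically finite map $T\dashrightarrow N$. A semistable family covering $N$ has Gieseker semistable fibers, by the remarks after \eqref{ext}. So it defines a morphism $T\to\overline{\mathfrak M}$, and every point of $N$ occurs as a fiber.

For a family $\sE$, a class $\alpha\in N^1(X)_{\mathbb R}$, and a smooth projective curve $\Gamma\to T$, put $c(\sE)=c_2(\sE)-\frac14c_1(\sE)^2$ and
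$$\theta_\alpha=\pr_{T*}\big(c(\sE)\,\alpha H^{d-2}\big)\in N^1(T)_{\mathbb R},\qquad
\lambda_\Gamma=\pr_{X*}\big(c(\sE)|_{X\times\Gamma}\big)\in N^1(X)_{\mathbb R}.$$
Thus $\lambda_\Gamma\cdot\alpha=\theta_\alpha\Gamma$. The goal of this section is the following result.

\begin{thm}\label{vanishing}
Consider a Frobenius cycle with $n\geq2$ and $\deg\psi\neq q^{2n}$. There are a semistable family covering $N$ and a nonzero nef class $\lambda$ on $X$ such that $\lambda^2=0$ and $\theta_\lambda=0$.
\end{thm}

\begin{cor}\label{fibration}
Under the same hypotheses, every strongly irreducible $E\in N$ comes from a curve.
\end{cor}
\begin{proof}
Restrict the family $\sE$ of the theorem to a smooth curve $\Gamma\to T$ having points $t_0,t_1$ with $\sE_{t_0}$ periodic and $\sE_{t_1}\cong E$. For a line bundle $B$ of large degree on $\Gamma$, the sheaf $W=\pr_{X*}(\sE\otimes B)$ is a vector bundle with $E$ as a quotient. By Grothendieck--Riemann--Roch, $c_1(W)=-\lambda_\Gamma$.

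For large $m$, the map from $W$ to $J=\pr_{X*}\big((\sE\otimes B)|_{X\times mt_0}\big)$ is injective on all fibers. The bundle $J$ is an iterated extension of copies of the \'etale trivial bundle $\sE_{t_0}$. Classes in $H^1(\sO)$ are killed by Frobenius pull backs and Artin--Schreier covers. Hence some $F^{a*}J$ is trivial on a connected Galois \'etale cover $X'$, say with group $G$. On $X'$, the subbundle $F^{a*}W$ then defines a morphism to a Grassmannian, under which $\sO(1)$ pulls back to $p^a\lambda_\Gamma$. So $\lambda_\Gamma$ is nef. Since $\lambda_\Gamma\cdot\lambda=\theta_\lambda\Gamma=0$, it is proportional to $\lambda$, and $\lambda_\Gamma^2=0$. The Stein factorization $f':X'\to C'$ therefore has $\dim C'\leq1$. It is $G$-equivariant, being determined by the class $\lambda_\Gamma$.

On $X'$, the bundle $F^{a*}E$ is a quotient with trivial determinant of a bundle pulled back from $C'$. Its classifying map to the relative Grassmannian over $C'$ contracts the fibers of $f'$. Hence $F^{a*}E|_{X'}=f'^*E'$ for a bundle $E'$ on $C'$. This pull back is stable, so $C'$ is a curve and $E'$ is simple. Elements of $G$ acting trivially on $C'$ thus act on $E'$ by scalars, and Lemma \ref{descent}(1) applies to $\ad(F^{a*}E)$.
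\end{proof}

We prepare the proof of the theorem with three lemmas. The first is Langton's algorithm \cite{langton} over a base of any dimension. Compare \cite{toma} for an analytic result of this kind. We give the proof because we need the exact form of the steps.

\begin{lem}\label{langton}
Let $T$ be a projective variety and $\sG$ a $T$-flat coherent sheaf on $X\times T$. Suppose the fibers are torsion free of rank two and the general fiber is Gieseker semistable. Then finitely many steps of the following form make all fibers Gieseker semistable: blow up a proper closed subscheme of $T$, with exceptional Cartier divisor $D$, and replace the pull back of $\sG$ by $\ker(\sG\to\sQ)$. Here $\sQ$ is flat over $D$, and $\sQ_t$ is the quotient of $\sG_t$ by its maximal destabilizing subsheaf $L_t$. The new fiber at $t\in D$ is an extension of $L_t$ by $\sQ_t$.
\end{lem}
\begin{proof}
Suppose some fiber is unstable, and let $P$ be the largest Hilbert polynomial of a rank one subsheaf of a fiber. A subsheaf $L_t$ with polynomial $P$ is the maximal destabilizing subsheaf, and $\Hom(L_t,\sG_t/L_t)=0$. So the relative Quot scheme of such subsheaves is a proper closed subscheme of $T$. Blow it up. After this base change the Quot scheme is $D$. Let $\sQ$ be the universal quotient and $\sG'=\ker(\sG\to\sQ)$. Since $D$ is Cartier, $\sG'$ is flat, and for $t\in D$ we have
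$$0\to \sQ_t\to\sG'_t\to L_t\to 0.$$
Rank one subsheaves of $\sG'_t$ therefore have polynomial smaller than $P$, unless this sequence splits.

Suppose it splits. Pull back to a discrete valuation ring $O$, with uniformizer $\pi$, centered at $t$ and not mapping into $D$. Then $D$ becomes $\Spec O/\pi^m$ for some $m$. Let $\sG''$ be the kernel of the retraction $\sG'\to\sQ_t$, and put $\sQ'=\sG/\sG''$. The subsheaf $\sQ_t\subset\sG'_t$ is the image of $\pi^m\sG$. Hence $\pi^{m+1}\sQ'=0$, and multiplication by $\pi^m$ identifies $\sQ'/\pi\sQ'=\sQ_t$ with $\pi^m\sQ'$. So $\sQ'$ is flat over $O/\pi^{m+1}$. Then $\Spec O/\pi^{m+1}$ maps into the Quot scheme $D$, a contradiction.

Thus $P$ decreases at each step. All fibers which occur have the same Hilbert polynomial and bounded $\mu_{\max}$, so they form a bounded family \cite{langer-ss}. By Grothendieck's lemma (\cite{hl}, 1.7.9), their saturated destabilizing subsheaves have only finitely many Hilbert polynomials. So the process stops.
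\end{proof}

\begin{lem}\label{free}
Let $T$ be a smooth variety and $\sE$ a $T$-flat sheaf on $X\times T$ with semistable fibers. If the general fiber is a balanced bundle, then so is every fiber. Consequently every irreducible closed $N\subset\mathfrak M$ is covered by a semistable family.
\end{lem}
\begin{proof}
Let $G$ be a fiber and $R=G^{**}$. Then $\det R$ is trivial and $c_2(R)H^{d-2}\leq0$, with equality only if $R/G$ is supported in codimension at least three. We claim that $R$ is balanced.

If $R$ is strongly semistable, Bogomolov's inequality (\cite{langer-ss}, 3.2) gives $c_2(R)H^{d-2}=0$, and $R$ is a numerically flat bundle. Otherwise let $F^{j*}R$ be the first unstable pull back, with maximal destabilizing subsheaf $L$. The canonical connection does not preserve $L$, so it gives a nonzero map $L^{\otimes2}\to\Omega^1_X$. By (B), $L^2\leq0$. Now \eqref{ext} for $F^{j*}R$ forces $c_2(R)H^{d-2}=\deg Z=0$. As $Z$ has codimension at least three, \eqref{ext} splits locally, and reflexivity gives $Z=\emptyset$. So $F^{j*}R$ is locally free, and hence so is $R$. This proves the claim.

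Suppose $G\neq R$, and let $x$ be a generic point of the support of $R/G$. Restrict $\sE$ to a smooth curve germ through the given point, with parameter $\pi$, whose other fibers are locally free. At $x$, the sheaf $\sE$ is locally free on the punctured spectrum of a regular local ring of dimension at least four. So $H^1_x(\sE)$ and $H^2_x(\sE)$ have finite length. Since $H^0_x(G)=0$ and $H^2_x(G)=H^2_x(R)=0$, multiplication by $\pi$ is injective on the first module and surjective on the second. Both therefore vanish, and $H^1_x(G)=0$. But $H^1_x(G)=(R/G)_x\neq0$. So $G=R$.

For the last assertion, choose a bundle on $X\times U$ inducing a dominant generically finite map $U\to N$. After shrinking $U$, embed it fiberwise in some $\sO_X(mH)^r$. The universal kernel on the Quot scheme extends it to a flat sheaf with torsion free fibers over a projective compactification of $U$. Apply Lemma \ref{langton}, pass to a smooth alteration \cite{dj}, and use the first assertion.
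\end{proof}

\begin{lem}\label{positive}
Let $\sE$ be a semistable family covering the variety $N$ of a Frobenius cycle, and put $\theta=\theta_H$. Then $\theta_\alpha$ is nef for nef $\alpha$, the class $\theta$ is big, and $\lambda=\pr_{X*}(c(\sE)\theta^{n-1})$ is nef.
\end{lem}
\begin{proof}
We use two properties of generalized theta divisors \cite{faltings}. Let $C$ be a smooth projective curve and $\sW$ a rank two bundle on $C\times T$ whose fibers have trivial determinant. If $\sW_t$ is semistable, a positive multiple of $\pr_{T*}c(\sW)$ is represented by an effective divisor avoiding $t$. If moreover the rational map from $T$ to the moduli space of bundles on $C$ is generically finite, this class is big.

Let $\alpha$ be ample and rational, and let $t\in T$. By the Mehta--Ramanathan theorems (\cite{hl}, 7.2), $\sE_t$ is $H$-semistable on a general complete intersection surface of large degree. There its saturated line subsheaves have $L^2\geq0$ and $L\cdot H\leq0$, hence $L\cdot\alpha\leq0$. Restricting once more, we find a curve whose class is a multiple of $\alpha H^{d-2}$ and on which $\sE_t$ is semistable. So $\theta_\alpha$ is nonnegative on all curves through $t$. This proves the first assertion.

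For a general complete intersection curve $C$ of large degree, the general $\sE_t|_C$ is stable. Also $\Hom(\sE_s,\sE_t)=\Hom(\sE_s|_C,\sE_t|_C)$ for all $s,t$, by Serre duality and Serre vanishing. So $\theta$ is big.

Finally, a periodic fiber is semistable on every smooth curve $C\to X$. So $\pr_{T*}c(\sE|_{C\times T})$ has an effective multiple. Its product with $\theta^{n-1}$, which is the degree of $\lambda$ on $C$, is therefore nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
Take a semistable family $\sE$ on $X\times T$ covering $N$, and let $\theta,\lambda$ be as in Lemma \ref{positive}. Then $\lambda\cdot\alpha=\theta_\alpha\theta^{n-1}$ and $\lambda\cdot H=\theta^n>0$.

\step{1} We describe the semistable reduction of $F^*\sE$, where $F$ is the absolute Frobenius of $X\times T$. An \emph{elementary step} replaces a family $\sG$ by $\sG'=\ker(\sG\to\sQ)$, where $D$ is a connected effective Cartier divisor on the base,
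$$0\to\sL\to\sG|_{X\times D}\to\sQ\to0$$
is an extension of line bundles, and the class $\omega$ of the $\sL_t$ satisfies $\omega^2=0$ and $\omega\cdot H>0$.

Consider the following property of a sheaf $G$ on $X$:
\begin{enumerate}
\item[$(*)$] $G$ is balanced, and $\Hom(L^{\otimes2},\Omega^1_X)\neq0$ for every line subsheaf $L\subset G$ of positive degree.
\end{enumerate}
The fibers of $F^*\sE$ have this property, by the canonical connection. Suppose a fiber with property $(*)$ is Gieseker unstable, with maximal destabilizing subsheaf $L$. Then $L\cdot H>0$, since otherwise $L$ would be numerically trivial. By (B) and \eqref{ext}, $L$ is a subbundle with $L^2=0$. An extension of $L$ by $L^{-1}$ again satisfies $(*)$, because its line subsheaves of positive degree inject into $L$. So Lemma \ref{langton}, applied to $F^*\sE$, preserves $(*)$. On a smooth alteration of the last blow up, it consists of elementary steps.

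Repeat this $e$ times. We get a smooth alteration $a:T'\to T$ and a semistable family $\sG$ on $X\times T'$, obtained from $a^*\sE$ by $e$ Frobenius pull backs and some elementary steps. Its general fiber is $F^{e*}\sE_{a(t)}$. After altering $T'$ further, there is a generically finite morphism $b:T'\to T$ such that $\sG$ and $b^*\sE$ are isomorphic over a dense open subset of $T'$. By construction $\deg b=\deg a\,\deg\psi$.

\step{2} We follow the characteristic classes through these operations. Let $A={\rm Pic}^0(X)_{\rm red}$, and let $\sP$ be the class of a normalized Poincar\'e bundle on $X\times A$. Besides the $\theta_\alpha$, a family has the class
$$\eta=\pr_{T\times A\,*}\big(c(\sE)\,\sP H^{d-2}\big)\in N^1(T\times A)_{\mathbb R}.$$
Frobenius pull back multiplies $\theta_\alpha$ and $\eta$ by $p^2$.

Both classes are determined by their degrees on general curves. Over a curve, modifying along a line bundle quotient on $X\times mt$, with kernel $\sL$, subtracts $m\,c_1(\sL_t)\times[t]$ from $c$. So an elementary step replaces $\theta_\alpha$ by $\theta_\alpha-(\omega\cdot\alpha)D$. It leaves $\eta$ unchanged, since $\sP$ is numerically trivial along $X$.

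Next, $\sG$ and $b^*\sE$ have the same classes $\theta_\alpha$ and $\eta$. Restrict both to a general curve and work near a point $t$. Rescale the generic isomorphism to an inclusion $b^*\sE\subset\sG$ which is nonzero on the fiber at $t$. Its determinant is a function on the curve. If this function vanishes at $t$, the image in $\sG_t$ has rank one, and it has degree zero by semistability. Its saturation $L$ is then a numerically trivial subbundle. The family $\ker(\sG\to\sG_t/L)$ is semistable, contains $b^*\sE$, and has the same classes as $\sG$. Induction on the order of vanishing of the determinant proves the assertion. We conclude that
\begin{equation}\label{scale}
q^2a^*\theta-b^*\theta\ \text{ is effective},\qquad (b\times1)^*\eta=q^2(a\times1)^*\eta .
\end{equation}

\step{3} We show that $\eta=0$. Let $h$ be a symmetric ample class on $A$. Since $\theta+h$ is big on $T\times A$, both classes $\theta+h\pm s\eta$ are pseudoeffective for some $s>0$. Pull them back by $b\times[q]$. Multiplication by $q$ on $A$ multiplies $h$ by $q^2$ and $\eta$ by $q$. By \eqref{scale}, the classes $q^2(a\times1)^*(\theta+h\pm qs\eta)$ are pseudoeffective. So $s$ can be replaced by $qs$. Iterating, we see that $\eta$ and $-\eta$ are both pseudoeffective, and $\eta=0$. By Step (2), $\eta$ also vanishes for all the intermediate families of Step (1).

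\step{4} Consider one of the elementary steps, and a smooth curve $\Gamma\to D$. We show that the class $\lambda_\Gamma$ of the family before the step is proportional to $\omega$. On $X\times\Gamma$ we have $c=-\ell^2$, where
$$\ell=\tfrac12\big(c_1(\sL)-c_1(\sQ)\big)=\omega+P+\delta .$$
Here $\delta$ is pulled back from $\Gamma$, and $P$ is the pull back of $\sP$ by a morphism $\Gamma\to A$. The cohomology class of $P$ lies in $H^1(X)\otimes H^1(\Gamma)$. Therefore the classes $P^3$, $P\delta$, $\delta^2$ and $\pr_{X*}P$ vanish. So
$$\ell^2PH^{d-2}=2\omega P^2H^{d-2},\qquad \lambda_\Gamma=\beta-2(\deg\delta)\,\omega,\quad\text{where }\beta=-\pr_{X*}(P^2).$$
The first number is zero because $\eta=0$. Thus $\omega\cdot\beta=0$. The class $\beta$ is nef, by the Hodge index theorem on the surfaces $C\times\Gamma$ for curves $C\to X$. Hence $\beta$ is proportional to $\omega$, and so is $\lambda_\Gamma$.

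It follows that, on $D$ and for every $\alpha$, the class $\theta_\alpha$ is numerically equal to $(\omega\cdot\alpha)\xi$, where $\xi=\theta_H/(\omega\cdot H)$. The class $\theta'_\alpha$ of the modified family is numerically equal on $D$ to $(\omega\cdot\alpha)(\xi-D)$. Therefore
\begin{equation}\label{jump}
\theta_\alpha^n-\theta_\alpha'^{\,n}=(\omega\cdot\alpha)\,D\sum_{i=0}^{n-1}\theta_\alpha^i\,\theta_\alpha'^{\,n-1-i}=\kappa\,(\omega\cdot\alpha)^n
\end{equation}
for a constant $\kappa$ independent of $\alpha$.

\step{5} Choose an orthogonal basis $\alpha_0,\dots,\alpha_r$ of $N^1(X)_{\mathbb R}$, with $\alpha_0$ a positive multiple of $H$, with $\alpha_0^2=1$, and with $\alpha_i^2=-1$ for $i>0$. Let $\Box=\partial_0^2-\partial_1^2-\dots-\partial_r^2$. To each family attach the polynomial $v(\alpha)=\theta_\alpha^n$. Since
$$\Box(\omega\cdot\alpha)^n=n(n-1)\,\omega^2\,(\omega\cdot\alpha)^{n-2}=0,$$
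equation \eqref{jump} shows that elementary steps do not change $\Box v$. Frobenius pull back multiplies $v$ by $p^{2n}$, and an alteration multiplies $v$ by its degree. For the polynomial $v$ of $\sE$ we obtain
$$\deg b\cdot\Box v=q^{2n}\deg a\cdot\Box v .$$
As $\deg\psi\neq q^{2n}$, this gives $\Box v=0$.

Evaluate at $\alpha=H$. Since $n\geq2$, we get $\theta_{\alpha_0}^2\theta^{n-2}=\sum_{i>0}\theta_{\alpha_i}^2\theta^{n-2}$. Multiply by $\theta^n$ and apply the Hodge index inequality on $T$ for the nef class $\theta$:
$$(\lambda\cdot\alpha_0)^2=\theta^n\,(\theta_{\alpha_0}^2\theta^{n-2})=\sum_{i>0}\theta^n\,(\theta_{\alpha_i}^2\theta^{n-2})\leq\sum_{i>0}(\lambda\cdot\alpha_i)^2 .$$
This says $\lambda^2\leq0$. Since $\lambda$ is nef, $\lambda^2=0$.

Finally, $\theta_\lambda$ is nef and $\theta_\lambda\theta^{n-1}=\lambda^2=0$. Write $\theta$ as the sum of an ample class $h'$ and an effective class, and replace the factors $\theta$ by $h'$ one at a time. This gives $\theta_\lambda h'^{\,n-1}=0$, so $\theta_\lambda=0$.
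\end{proof}

\section{Proof of the Main theorem}

\begin{lem}\label{shtuka}
Consider a Frobenius cycle with $n=1$ in which all $V_i$ are birational. Then there is a shtuka on $X$ which has every point of $N$ as a fiber.
\end{lem}
\begin{proof}
Let $T$ be the smooth projective model of $N$. The $k$-morphism $\psi:T\to T$ is purely inseparable of degree $q$. By Lemma \ref{periodic} we may replace $e$ by a multiple and assume that $\psi$ fixes a point $t_0$. Since $\psi^*k(T)=k(T)^q$, the rule $\psi^*(\sigma u)=u^q$ defines an automorphism $\sigma$ of the field $k(T)$. It raises constants to the $q$-th power and preserves each space $H^0(T,\sO(mt_0))$. By Lang's theorem these spaces have $\sigma$-fixed bases. Hence $T=T_0\otimes k$ for a curve $T_0$ over $\F_q$, and $\psi$ is the base change of the $q$-Frobenius of $T_0$.

By Tsen's theorem there is a universal bundle over a dense open subset of $T$. As in the proof of Lemma \ref{free}, it extends to a semistable family $\sE$ on $X\times T$. No change of the base is needed, because $T$ is a smooth curve. Every point of $N$ is a fiber of $\sE$.

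Put $\tau=F^e\times{\rm id}_{T_0}$. The composite $\tau\circ({\rm id}_X\times\psi)$ is the $e$-th power of the absolute Frobenius of $X\times T$. So for general $t$,
$$(\tau^*\sE)_{\psi(t)}\cong F^{e*}\sE_t\cong\sE_{\psi(t)} .$$
These bundles are simple. Hence $\tau^*\sE\cong\sE$ over a dense open subset of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E$ be numerically flat with monodromy $\SL_2$. By Lemma \ref{irred}, all $F^{j*}E$ are strongly irreducible points of $\mathfrak M$. The closures of the sets $\{F^{j*}E: j\geq j_0\}$ stabilize to a closed set $Z$. The map $\phi$ is defined on a dense subset of $Z$ and has dense image in $Z$. So it permutes the irreducible components of $Z$, mapping each dominantly to the next. No component is a point, since a periodic bundle is not strongly irreducible. After replacing $E$ by a Frobenius pull back, we may thus assume that $E$ lies in the variety $N$ of a Frobenius cycle.

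If some $V_i$ has degree greater than one, renumber the cycle and apply Proposition \ref{higgs}. It shows that $E$ comes from a curve. Otherwise $\deg\psi=q^n\neq q^{2n}$. If $n\geq2$, then $E$ comes from a curve by Corollary \ref{fibration}. If $n=1$, apply Lemma \ref{shtuka}. The orbit of $E$ in $N$ is infinite, so one of its points is a fiber at some $t\notin S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{etale}]
Let $\Sigma$ be the set of bundles $E_\rho$ with $\rho$ of nonsolvable image. They are stable, $E_\rho$ determines $\rho$ up to conjugacy, and $\phi$ permutes $\Sigma\subset\mathfrak M$. The closure of $\Sigma$ therefore consists of finitely many points and finitely many Frobenius cycles. Let $N$ be a component of positive dimension. Conditions (B) and (C) are preserved by extension of the algebraically closed ground field, so our results apply to the geometric generic member $E$ of $N$.

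We claim that $E$ is strongly irreducible. If not, by openness of stability there is one Galois \'etale cover $X'$ on which $\rho$ is reducible for all $E_\rho\in N\cap\Sigma$. A reducible normal subgroup of a nonsolvable subgroup of $\SL_2$ is central. Since $\pi_1^{\text{\'et}}(X')$ has finitely many quadratic characters, $N\cap\Sigma$ would be finite, a contradiction.

If $n=1$ and all $V_i$ are birational, Lemma \ref{shtuka} supplies a shtuka for $N$. In all other cases $E$ comes from a curve, as in the proof of Theorem \ref{main}. The fibration is defined over $k$, because it is determined by a semiample class, which can be specialized to $k$. By Lemma \ref{descent}(2) and periodicity, $\ad E_\rho$ is trivial on its generic fiber for all $E_\rho\in N$. So these $\rho$ are projectively trivial on the geometric generic fiber.

Finally, if $\rho$ takes values in $\SL_2(\F_{p^m})$, then $E_\rho$ is fixed by $\phi^m$. Let $N$ be one of the curves to which Lemma \ref{shtuka} was applied. If $\phi^m$ preserves $N$, it is purely inseparable of degree $p^m$ there, and has $O(p^m)$ fixed points by Weil's bound. Otherwise its fixed points on $N$ lie in the finite intersection of $N$ with the other components.
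\end{proof}

\section{An example}\label{example}

We give a surface which satisfies (B) and (C) and on which shtukas are needed. Let $K=\F_q((t))$, let $k$ be a completed algebraic closure of $K$, and let $\Omega=\mathbb P^1_k\setminus\mathbb P^1(K)$. Stix and Vdovina (\cite{sv}, Theorem C) construct smooth projective surfaces $X=\Lambda\backslash(\Omega\times\Omega)$, where $\Lambda$ is a torsion free irreducible cocompact arithmetic lattice coming from a quaternion algebra over $\F_q(t)$. After passing to a subgroup of finite index, we may assume that $\Lambda$ consists of quaternions of norm one. By strong approximation, both projections of $\Lambda$ to $\SL_2(K)$ are dense, and reduction gives surjections $\rho_v:\Lambda\to\SL_2(\F_v)$ for almost all places $v$. These are representations of $\pi_1^{\text{\'et}}(X)$.

We have $\Omega^1_X=M_1\oplus M_2$, where $M_i$ is spanned by $dz_i$. We claim that $H^0(X,M_i^{\otimes m})=0$ for $m>0$. Let $g(z_1,z_2)\,dz_1^m$ be $\Lambda$-invariant. The function $|g|\,{\rm dist}(z_1,K)^m$ is $\Lambda$-invariant, hence bounded. Bounded holomorphic functions on $\Omega$ are constant, so $g$ does not depend on $z_2$. Then $g\,dz_1^m$ is invariant under all of $\SL_2(K)$. Translations show that $g$ is constant, and diagonal matrices show that $g=0$. The same argument applies to $M_2$.

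A line bundle violating (B) would be big and would map nontrivially to some $M_i$, contradicting the claim. Taking norms, we see that \'etale covers of $X$ have no nonzero global $1$-forms. So (B) and (C) hold.

Now let $\Phi$ be an integral fiber of any fibration of $X$. If $\rho_v$ is projectively trivial on the geometric generic fiber, then it is so on $\Phi$, by semicontinuity of $h^0(\ad E_{\rho_v})$. Since $\Omega\times\Omega$ contains no complete curve, a connected component of the preimage of $\Phi$ is stabilized by some $\gamma\neq\pm1$ in $\Lambda$. The element $\rho_v(\gamma)$ lies in the monodromy on $\Phi$, and it is central for only finitely many $v$. Thus each fibration accounts for only finitely many $\rho_v$, and shtukas are needed in Corollary \ref{etale}.

Infinitely many $E_{\rho_v}$ lie on one component $N$ in the proof of that corollary. Its geometric generic member has monodromy $\SL_2$, and by Lemma \ref{descent}(2) it does not come from a curve. So shtukas are needed in Theorem \ref{main} as well.

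\end{document}
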